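\documentclass[11pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ass}[thm]{Assumption}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}

\title{The Bray--Rutenberg coarsening rate for the fractional Allen--Cahn equation with generic initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A quenched two-phase system consists of domains whose typical size grows in time. For interactions which decay like $|x|^{-d-\sigma}$ with $0<\sigma<1$, Bray and Rutenberg predicted that this size is $t^{1/(1+\sigma)}$. Some solutions never coarsen, so growth at this rate can only hold for generic data. We prove such growth for the fractional Allen--Cahn equation in every dimension $d\ge1$.

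More precisely, along any increasing line of initial data, almost every solution has interfacial area $O(\ell^{d-1})$ in the ball of radius $\ell=t^{1/(1+\sigma)}$, on average in $\log t$. For independent, symmetric random data with a bounded density, the length scale defined by the energy is at least $c\,t^{1/(1+\sigma)}$ in the same averaged sense, and at least $c\,t^{1/(1+\sigma)}/\log t$ at every large time. An upper bound with the same exponent holds along a sequence of times.

The proof patches the envelope of displaced copies of the solution and a corrector into a growing subsolution of the linearized equation. It requires no description of the collisions and singularities of the interfaces.
\end{abstract}

\tableofcontents

\section{Introduction}

When a disordered ferromagnet is cooled quickly, it splits into domains of two phases. Small domains disappear, large domains merge, and the pattern becomes coarser. A basic question in the theory of phase ordering is how fast this happens.

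For long-range interactions the standard continuum model is the Allen--Cahn equation with the fractional Laplacian of order $\sigma$. If $\sigma<1$, then the boundary of a domain of size $R$ feels a force of order $R^{-\sigma}$. Such a domain should therefore live for a time $R^{1+\sigma}$, and the pattern at time $t$ should have the length scale
\begin{equation}\label{ell}
 \ell(t):=t^{1/(1+\sigma)} .
\end{equation}
This is the Bray--Rutenberg law. The argument assumes that the forces do not cancel. They do cancel at every equilibrium, however fine its pattern is. A proof must therefore show that a typical solution does not linger near any fine pattern. In this paper we give such a proof.

\subsection{Position in the literature}

The law \eqref{ell} was obtained in \cite{Bray,BR} under the hypothesis that the pattern is statistically self-similar. See \cite{LC} for one dimension and \cite{CMJ} for simulations of the long-range Ising model.

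The best known rigorous tool for coarsening is the method of Kohn and Otto \cite{KO}. It applies to conserved dynamics and bounds the growth from above in a time-averaged sense. Bounds from below need an assumption on the data. This obstacle is discussed by Hairer, L\^e and Rosati \cite{HLR}, who describe for the classical Allen--Cahn equation how fronts emerge from random data and how they move on bounded intervals of rescaled time.

For the fractional equation, the available results concern prepared layers. In one dimension, Gonz\'alez and Monneau \cite{GM} derived the motion of finitely many layers from barriers that consist of layers and correctors. Patrizi and Valdinoci \cite{PV} passed through the collision of two or three layers by taking the minimum of two displaced supersolutions. By patching such barriers together, van Meurs and Patrizi \cite{vMP} treated all collisions of any finite number of layers for $\sigma=1$. For $d\ge2$ and $\sigma<1$, Hasani and Patrizi \cite{HP1,HP2} obtained the sharp-interface limit for one front and for finitely many nested fronts. These results give no rate of coarsening. To our knowledge, no such rate has been proved for the fractional equation.

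The work closest to ours is stationary. Cinti, Serra and Valdinoci \cite{CSV} proved that stable nonlocal minimal surfaces have area $O(R^{d-1})$ in a ball of radius $R$. Cabr\'e, Cinti and Serra \cite{CCS} proved the corresponding bound for stable solutions of the fractional Allen--Cahn equation. Both proofs compare a solution with its localized translates through the second variation of the energy. We show that generic time-dependent solutions obey the same bound at the radius $\ell(t)$, on average in $\log t$.

\subsection{Main results}

Fix $d\ge1$ and $\sigma\in(0,1)$. We consider
\begin{equation}\label{AC}
 \partial_tu=\cI u+f(u)\quad\text{in }(0,\infty)\times\R^d,\qquad f(u):=u-u^3,
\end{equation}
where
\[
 \cI\varphi(x):=\int_{\R^d}\big(\varphi(x+y)-\varphi(x)\big)K(y)\,dy,\qquad K(y):=|y|^{-d-\sigma}.
\]
Initial data are measurable and take values in $[-1,1]$. We measure the amount of interface in the ball $B_{\ell(t)}$ around the origin by
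\[
 \cA(t):=\frac1{\ell(t)^{d-1}}\int_{B_{\ell(t)}}\Big(|\nabla u|+\big(\tfrac56-u^2\big)_+\Big)(t,x)\,dx .
\]
The first term counts the area of the level sets. The second term counts the volume in which $u$ is not close to $\pm1$. One flat interface through the ball gives $\cA\sim1$, while a pattern with domains of size $R\ll\ell$ gives $\cA\sim\ell/R$. We also set
\[
 k(x):=(1+|x|)^{-d-\sigma},\qquad \|\varphi\|:=\int_{\R^d}k\,|\varphi| .
\]

\begin{thm}[Generic data]\label{t1}
There exist $c,C>0$, depending only on $d$ and $\sigma$, such that the following holds. Let $u_0$ and $\psi\ge0$ be bounded and measurable with $\|\psi\|>0$, and let $J$ be an interval such that $|u_0+h\psi|\le1$ for $h\in J$. Let $\cA^h$ correspond to the solution of \eqref{AC} with initial datum $u_0+h\psi$. Then
\begin{equation}\label{expmom}
 \int_J\exp\Big(c\int_1^T\cA^h(t)\,\frac{dt}t\Big)\,dh\le\frac{T^C}{\|\psi\|}\qquad\text{for all }T\ge2 .
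\end{equation}
Moreover, for almost every $h\in J$,
\begin{equation}\label{ae}
 \limsup_{T\to\infty}\frac1{\log T}\int_1^T\cA^h(t)\,\frac{dt}t\le C .
\end{equation}
\end{thm}

The perturbation $\psi$ may have arbitrarily small support. The solution $u\equiv0$ shows that exceptional values of $h$ do occur.

Next we turn to the random data which model a quench.

\begin{ass}[Random initial data]\label{a}
The initial datum equals $Y_j$ on $j+[0,1)^d$, where $(Y_j)_{j\in\Z^d}$ is a stationary family with values in $[-1,1]$. The conditional law of $Y_0$ given all other variables has a density bounded by a constant $D$.
\end{ass}

Write $\langle\varphi\rangle:=\mathbb E\int_{[0,1)^d}\varphi$. Following \cite{BR}, we define the length scale $L(t)$ through the energy per unit volume:
\[
 E(t):=\frac14\int_{\R^d}\big\langle(u(t,\cdot+y)-u(t,\cdot))^2\big\rangle K(y)\,dy+\frac14\big\langle(1-u(t,\cdot)^2)^2\big\rangle,
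 \qquad L(t):=E(t)^{-1/\sigma}.
\]

\begin{thm}[Random data]\label{t2}
Let Assumption \ref{a} hold.
\begin{enumerate}
\item[(i)] There exist $c,C>0$, depending only on $d,\sigma,D$, such that for all $T\ge2$
\[
 \frac1{\log T}\int_1^T\frac{t^{1/(1+\sigma)}}{L(t)}\,\frac{dt}t\le C
 \qquad\text{and}\qquad
 L(T)\ge c\,\frac{T^{1/(1+\sigma)}}{\log T}.
\]
\item[(ii)] Suppose in addition that $(Y_j)$ is ergodic and has the same law as $(-Y_j)$. Then there are arbitrarily large $t$ with $L(t)\le t^{1/(1+\sigma)}(\log t)^{3/\sigma}$. Consequently,
\[
 \liminf_{t\to\infty}\frac{\log L(t)}{\log t}=\frac1{1+\sigma}.
\]
\end{enumerate}
\end{thm}

Both parts apply to independent variables with a common even, bounded density. Below the scale $L(t)$ the solution is close to one of the constants $\pm1$; see \eqref{corr}.

One step of our proof resembles the device by which \cite{PV,vMP} pass through a collision. The envelope of displaced barriers is again a barrier, and it changes a pair of opposite layers in a way that no single displacement does. We take the envelope of copies of the solution itself, with infinitesimal displacements in all directions. The envelope then becomes $|\nabla u|$. It is a subsolution of the linearized equation, and it is a strict one as soon as differently oriented layers are present. Hence a fine pattern amplifies every positive perturbation. Along an increasing family of bounded solutions, a large amplification is possible only for few parameters.

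\subsection{Discussion}

The use of ordered families to obtain generic stability goes back to the theory of monotone dynamical systems \cite{Hirsch}. It is also the basis of the work on generic mean curvature flow in \cite{CCMS}. The observation that the interaction between differently oriented interfaces controls their area is from \cite{CSV,CCS}. The new step here is to localize this interaction along the evolution at the sharp scale. A cut-off at distance $\ell$ produces an error of order $\ell^{-1}$ inside a layer, whereas the effect to be detected is of order $\ell^{-1-\sigma}$. We remove this error with a corrector and a quantitative rigidity lemma.

The averaged bounds in \eqref{ae} and in Theorem \ref{t2}(i) lose no logarithm. Our upper bound on $L$ is weaker. It shows that the exponent is optimal, but we do not prove it at all large times, and we do not prove self-similarity. The proof uses $\sigma<1$ throughout. For $d\ge2$ this is the range in which the predicted exponent differs from $1/2$.

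\subsection{Organization of the paper}

Section \ref{s:pre} collects the linear estimates and the properties of the layer solution. Theorem \ref{t1} is proved in Section \ref{s:pf}, which starts with an outline. Theorem \ref{t2} is deduced from it in Section \ref{s:random}.

\section{Preliminaries}\label{s:pre}

\paragraph{Notation.}
The constants $c,C>0$, and those implicit in $O(\cdot)$, depend only on $d$ and $\sigma$, and in Section \ref{s:random} also on $D$. We write $x=(x_1,x')$, and we regard functions on $\R$ as functions of $x_1$ on $\R^d$. On such functions $\cI$ acts as a positive multiple of the one-dimensional operator.

\paragraph{Properties of $\cI$.}
The kernel $p_\tau$ of $e^{\tau\cI}$ is comparable to $\tau(\tau^{1/\sigma}+|x|)^{-d-\sigma}$, and $|\nabla p_1|\le Ck$; see \cite{BG,BJ}. Together with the semigroup property this gives $k*k\le Ck$ and
\begin{equation}\label{heat}
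 p_\tau*k\le C(1+\tau)k,\qquad p_\tau\ge c\min\{\tau,\tau^{-d/\sigma}\}\,k,\qquad
 \int p_\tau(x)\min\Big\{1,\frac{|x|}\ell\Big\}dx\le C\tau\ell^{-\sigma}.
\end{equation}
We also use that $k(x-y)\ge k(x)k(y)$.

For $\tau\le1$ the semigroup gains $\sigma/2$ derivatives in the H\"older scale at the integrable cost $C\tau^{-1/2}$. Iterating this in Duhamel's formula shows that the solution of \eqref{AC} is smooth for $t>0$, and that each of its derivatives is bounded for $t\ge1$, uniformly in the data. The comparison principle gives $|u|\le1$.

We denote the commutator with a function $\chi$ by
\[
 [\cI,\chi]\varphi(x):=\cI(\chi\varphi)(x)-\chi(x)\cI\varphi(x)=\int\big(\chi(x+y)-\chi(x)\big)\varphi(x+y)K(y)\,dy .
\]
If $|\chi|\le C$ and $|\nabla\chi|\le C/\ell$, then for bounded Lipschitz functions $\varphi$
\begin{equation}\label{comm}
 \big|[\cI,\chi]\varphi\big|\le C\ell^{-\sigma}\|\varphi\|_\infty,\qquad
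 \big|[\cI,\chi]\partial_i\varphi(x)\big|\le\frac C\ell\int|\varphi(x+y)-\varphi(x)|K(y)\,dy .
\end{equation}
For the second bound, write $\partial_i\varphi(x+y)=\partial_{y_i}(\varphi(x+y)-\varphi(x))$ and integrate by parts.

\begin{lem}[Linear equations]\label{l:lin}
Let $b$ be bounded. The fundamental solution $G_b$ of $\partial_t-\cI-b$ satisfies
\[
 e^{\tau\inf b}\,p_\tau(x-y)\le G_b(t,x;t-\tau,y)\le e^{\tau\sup b}\,p_\tau(x-y).
\]
If $|b|+|\nabla b|\le C$, then bounded solutions of $\partial_tv=\cI v+bv$ satisfy
\begin{equation}\label{smooth}
 |v(t,\cdot)|+|\nabla v(t,\cdot)|\le C\,k*|v(t-1,\cdot)| .
\end{equation}
\end{lem}

\begin{proof}
The first statement follows from the Feynman--Kac formula. The process generated by $\cI$ is a Brownian motion, with kernel $g_s$, evaluated along an independent subordinator $T_s$. Conditioning on the subordinator and on the endpoint gives
\[
 G_b(t,x;t-1,y)=\mathbb E\Big[g_{T_1}(x-y)\exp\int_0^1b\Big(t-s,\,x+\frac{T_s}{T_1}(y-x)+Z_s\Big)ds\Big],
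\]
where the bridge $Z$ does not depend on $x$ or $y$. The vectors $\nabla g_s(x-y)$, $s>0$, all have the same direction, so $\mathbb E|\nabla g_{T_1}|=|\nabla p_1|$. Hence $|\nabla_xG_b|\le C(|\nabla p_1|+p_1)(x-y)\le Ck(x-y)$.
\end{proof}

\paragraph{The layer solution.}
We take the following result from \cite{CS}; see also \cite{PSV}.

\begin{lem}[Properties of $Q$]\label{l:Q}
Up to translation, there is exactly one nondecreasing solution $Q$ of $\cI Q+f(Q)=0$ on $\R$ with $Q(\pm\infty)=\pm1$. It is smooth and satisfies $0<Q'(\xi)\le C(1+|\xi|)^{-1-\sigma}$.
\end{lem}

We normalize $Q(0)=0$ and write $Q_a:=Q(\cdot+a)$.

\paragraph{The core and the linearized equation.}
Set
\[
 q(u):=\big(\tfrac52-3u^2\big)_+,\qquad H(u):=\int_0^uq,\qquad H_*:=H(1),\qquad f_0:=f-H .
\]
Then $f_0'=\min\{f',-\frac32\}\in[-2,-\frac32]$ on $[-1,1]$. Given a solution $u$, we abbreviate $q=q(u)$ and call
\[
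 \cC:=\{(t,x):u(t,x)^2\le\tfrac56\}
\]
the \emph{core}. Outside the core we have $q=0$ and $H(u)=\pm H_*$.

Let $\cP:=\partial_t-\cI-f'(u)$ be the linearized operator, so that $\cP\nabla u=0$ and $\cP\partial_tu=0$. Let $G$ be the fundamental solution of $\partial_t-\cI-f_0'(u)$. By Lemma \ref{l:lin},
\begin{equation}\label{G}
 e^{-2\tau}p_\tau(x-y)\le G(t,x;t-\tau,y)\le e^{-3\tau/2}p_\tau(x-y).
\end{equation}

We will translate the space-time point under consideration to $P:=(0,0)$ and look back over a time $S$. We call $u$ \emph{admissible} if it solves \eqref{AC} on $[-S-2,0]\times\R^d$, $|u|\le1$ and $P\in\cC$. Put
\[
 \cG[\phi]:=\int_0^S\!\!\int G(0,0;-\tau,y)\,\phi(-\tau,y)\,dy\,d\tau .
\]
If $\varphi$ and $\cP\varphi$ are bounded, Duhamel's formula gives
\begin{equation}\label{duh}
 \varphi(P)=\cG[q\varphi+\cP\varphi]+O\big(e^{-3S/2}\|\varphi\|_\infty\big),
\end{equation}
and the last term is nonnegative if $\varphi\ge0$. This formula does not need $P\in\cC$.

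Any sequence of admissible solutions with $S\to\infty$ has a subsequence which converges locally uniformly, with all derivatives, to an admissible solution with $S=\infty$. By the Feynman--Kac formula and dominated convergence, $\cG$ passes to the limit along bounded, pointwise convergent integrands. If $S=\infty$, $\varphi$ is bounded and $\cP\varphi=0$, then \eqref{duh} at an arbitrary base point shows that
\begin{equation}\label{ancient}
 \varphi\ge0\ \text{ on }\{q>0\}\quad\Longrightarrow\quad\varphi\ge0\ \text{ everywhere}.
\end{equation}

\begin{lem}[Local mass of $G$]\label{l:Gamma}
For $\ell\ge1$ let $\Gamma(\tau):=\int G(0,0;-\tau,y)\,k(y/\ell)\,dy$. Then $\Gamma(\tau)\le e^{-3\tau/2}$,
\[
 \int_\tau^S\Gamma\le C\,\Gamma(\tau)\qquad\text{and}\qquad G(0,0;-\tau-1,y)\ge c\,\Gamma(\tau)\,(\ell+|y|)^{-d-\sigma}.
\]
\end{lem}

\begin{proof}
The first bound follows from \eqref{G}. By scaling and \eqref{heat}, $p_s*k(\cdot/\ell)\le C(1+s)k(\cdot/\ell)$. The Chapman--Kolmogorov identity then gives $\Gamma(\tau+s)\le C(1+s)e^{-3s/2}\Gamma(\tau)$, which implies the second bound. The third follows from the same identity with $s=1$, since $1+|y-\tilde y|\le(\ell+|y|)(1+|\tilde y|/\ell)$.
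\end{proof}

\section{Proof of Theorem \ref{t1}}\label{s:pf}

Theorem \ref{t1} is a consequence of the following estimate, which holds for every solution. Set
\[
 N(t):=\ell(t)^{1-d}\int_{B_{3\ell(t)}}q(u(t,x))\,dx .
\]

\begin{prop}[Interfaces amplify perturbations]\label{p:main}
There exist $\kappa,A,C>0$, depending only on $d$ and $\sigma$, such that the following holds. Let $u$ solve \eqref{AC}, and let $w$ solve $\cP w=0$ with a bounded initial datum $w(0,\cdot)\ge0$ such that $\|w(0,\cdot)\|=1$. Then
\[
 \exp\Big(\kappa\int_1^TN(t)\,\frac{dt}t\Big)\le C+CT^A\int_1^{T+1}w(t,0)\,dt\qquad\text{for all }T\ge2 .
\]
\end{prop}

\subsection{Outline of the proof of Proposition \ref{p:main}}

By \eqref{duh}, it suffices to build a subsolution on the core. Its main part is $\chi|\nabla u|$, where the weight $\chi$ varies on the scale $\ell$. We modify it in three ways.

First, we take the maximum with a small multiple of $1-u^2$. This covers the parts of the core which contain no layer (Section \ref{s:nolayer}).

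Second, we also allow small displacements in time. The envelope then exceeds each single displacement by an amount $X\ge0$, which we call the \emph{gain} (Section \ref{s:gain}). If the gain is large compared with $\ell^{-1}$, it pays for the error caused by $\chi$, whatever the interfaces look like. If it is not, then $u$ is close to one flat layer, with an error of order $\delta=(X\ell^{1-\sigma}+\ell^{-2\sigma})^{1/2}$ (Section \ref{s:rigid}).

Third, we add a corrector which cancels the error of order $\ell^{-1}$ for a flat layer. The remaining error is $O(\delta/\ell)$, and this is at most $X/2+C\ell^{-1-\sigma}$ (Section \ref{s:corr}).

The unused half of the gain controls the volume of the core. At the scale $\ell=\ell(t)$ the subsolution can therefore grow at the rate $(\kappa N-A)/t$. In Section \ref{s:patch} we patch the local estimates together in time.

\subsection{Preparation}

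\begin{lem}[Choice of $\e$]\label{l:eps}
There exists $\e\in(0,1)$ such that every admissible $u$ with $S\ge1/\e$ satisfies
\[
 \cG\big[q\max\{|\nabla u|,\e(1-u^2)\}\big]\ge\e\,(1-u(P)^2)+\e^2 .
\]
\end{lem}

\begin{proof}
Write $g:=1-u^2$. If the claim fails, there are $\e_j\to0$ and admissible solutions with $S_j\to\infty$ such that $\cG[q|\nabla u|]\le2\e_j$ and $\cG[qg]\le g(P)+\e_j$. A limit $u$ satisfies $\cG[qg]\le g(P)$, and $\nabla u=0$ on $\{q>0\}$. By \eqref{ancient} it is constant in space. Then $\cP g=-2u^2g-(1-3u^2)g=-g^2$, and \eqref{duh} gives $g(P)=\cG[qg]-\cG[g^2]$. Since $g(P)\ge\frac16$, we have $\cG[g^2]>0$, which is a contradiction.
\end{proof}

We fix this $\e$. For large $\ell$ we set
\[
 S:=2\log\ell,\qquad\lambda:=\ell^{(\sigma-1)/2},\qquad Du:=(\nabla u,\lambda\,\partial_tu),\qquad
 M=M_\ell:=\max\{|Du|,\e(1-u^2)\}.
\]
Thus $\e/6\le M\le C$ on the core, and $e^{-3S/2}=\ell^{-3}$. We consider weights $\chi\in C_c^2(B_{2\ell})$ with
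\begin{equation}\label{chi}
 \chi\ge0,\qquad\chi(0)=1,\qquad\chi\ge1/C_0\ \text{ on }B_\ell,\qquad|\nabla^j\chi|\le C_0\ell^{-j}\quad(j=0,1,2).
\end{equation}
The constant $C_0$ depends only on $d$ and is fixed in Section \ref{s:patch}. On the core we define the corrector $\gamma$ and the approximate subsolution $\Phi$ by
\[
 \gamma:=Q^{-1}(u)\,\nabla u\cdot\nabla\chi(0),\qquad\Phi:=\chi M-\gamma .
\]
Note that $|\gamma|\le C/\ell$.

\begin{prop}[Local estimate]\label{p:loc}
For $\ell$ large enough, every admissible $u$ and every $\chi$ as in \eqref{chi} satisfy
\[
 \cG[q\Phi]-\Phi(P)\ge c\,\Sigma-C\ell^{-1-\sigma},\qquad
 \Sigma:=\ell^{-d-\sigma}\int_0^{S-1}\Gamma(\tau)\int\chi(y)\,q(u(-\tau-1,y))\,dy\,d\tau .
\]
\end{prop}

We prove this in Sections \ref{s:nolayer}--\ref{s:corr}.

\subsection{Points without a layer}\label{s:nolayer}

Suppose that $M(P)=\e(1-u(P)^2)$. By \eqref{heat} and \eqref{G},
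\begin{equation}\label{far}
 \cG\big[\min\{1,|y|/\ell\}\big]\le C\ell^{-\sigma}.
\end{equation}
Hence $\cG[q\Phi]\ge\cG[qM]-C\ell^{-\sigma}$, and Lemma \ref{l:eps} yields $\cG[q\Phi]-\Phi(P)\ge\e^2-C\ell^{-\sigma}$. Since $\Sigma\le C\ell^{-\sigma}$, Proposition \ref{p:loc} holds in this case.

\subsection{The gain from taking the envelope}\label{s:gain}

From now on $M(P)=|Du(P)|$. Then $|\nabla u(P)|\ge\e/7$ for large $\ell$. Rotate the coordinates so that $\nabla u(P)$ points in the direction $\mathbf e_1$, and set
\[
 V:=\frac{\partial_tu(P)}{\partial_1u(P)},\qquad\alpha:=(1+\lambda^2V^2)^{-1/2},\qquad n:=\alpha(\mathbf e_1,\lambda V).
\]
Then $|V|\le C$, and $n$ is the direction of $Du(P)$. Define
\[
 \varphi:=n\cdot Du=\alpha(\partial_1u+\lambda^2V\partial_tu),\qquad z:=M-\varphi\ge0,\qquad X:=\cG[q\chi z].
\]
We have $\cP\varphi=0$ and $\varphi(P)=M(P)$. From $\big|Du-|Du|n\big|^2=2|Du|(|Du|-\varphi)\le Cz$ we obtain
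\begin{equation}\label{tilt}
 |\nabla_{x'}u|+(\partial_1u)_-+\lambda\,|\partial_tu-V\partial_1u|\le C\sqrt z .
\end{equation}
On the core, $\e/6\le M=z+\alpha\partial_1u+O(\lambda^2)$. Thus, for large $\ell$,
\begin{equation}\label{area}
 c\,q\le qz+\alpha\,\partial_1H(u)\qquad\text{everywhere}.
\end{equation}
Testing \eqref{area} with $\chi$ gives $\int\chi qz\ge c\int\chi q-C\ell^{d-1}$ at each time. By Lemma \ref{l:Gamma},
\begin{equation}\label{XSigma}
 X\ge c\,\Sigma-C\ell^{-1-\sigma}.
\end{equation}

Since $\cP(\chi\varphi)=-[\cI,\chi]\varphi$, formula \eqref{duh} for $\chi\varphi$ yields
\begin{equation}\label{split}
 \cG[q\Phi]-\Phi(P)=X+\cE+O(\ell^{-3}),\qquad
 \cE:=\cG\big[[\cI,\chi]\varphi\big]-\cG[q\gamma]+\gamma(P).
\end{equation}
By \eqref{comm} and $\lambda^2\ell^{-\sigma}=\ell^{-1}$,
\begin{equation}\label{crude}
 [\cI,\chi]\partial_1u=O(\ell^{-1}),\qquad[\cI,\chi]\varphi=[\cI,\chi]\partial_1u+O(|V|/\ell).
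\end{equation}
In particular $|\cE|\le C_1/\ell$ for some constant $C_1$. In view of \eqref{XSigma} and \eqref{split}, Proposition \ref{p:loc} follows once we show that
\begin{equation}\label{goal}
 |\cE|\le\tfrac12X+C\ell^{-1-\sigma}.
\end{equation}
This is clear if $X\ge2C_1/\ell$. We may therefore assume that
\begin{equation}\label{small}
 X\le2C_1/\ell .
\end{equation}

\subsection{A small gain forces a single flat layer}\label{s:rigid}

Put
\[
 \bar X:=X+\ell^{-1-\sigma},\qquad\delta:=\lambda^{-1}\sqrt{\bar X},\qquad r:=\tfrac14\bar X^{-1/(1+\sigma)} .
\]
By \eqref{small} and $\sigma/(1+\sigma)<\frac12$,
\begin{equation}\label{scales}
 c\,\ell^{1/(1+\sigma)}\le r\le\ell/4,\qquad\ell^{-\sigma}+r^{-\sigma}\le C\delta,\qquad\delta\le C\ell^{-\sigma/2}.
\end{equation}

\begin{lem}[Rigidity]\label{l:rigid}
Assume \eqref{small} and let $\ell$ be large. Then $|V|\le C\delta$, and there is $a\in\R$ such that
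\[
 \|u(-\tau,\cdot)-Q_a\|\le C\delta\,e^{1.1\tau}\qquad\text{for }1\le\tau\le S+1 .
\]
\end{lem}

\begin{proof}
Here $o(1)$ refers to $\ell\to\infty$ and is uniform in $u$ and $\chi$. Let $Z(\tau):=\int_{B_\ell}k\,(qz)(-\tau,\cdot)$. By \eqref{heat} and \eqref{G},
\begin{equation}\label{Z}
 \int_1^Se^{-2.1\tau}Z(\tau)\,d\tau\le CX .
\end{equation}
We fix $\tau_0\in[1,2]$ with $Z(\tau_0)\le CX$.

\smallskip
\emph{Step 1: qualitative closeness.} Let $a_0:=Q^{-1}(u(P))$, which is bounded. We claim that $V=o(1)$, and that $u-Q_{a_0}=o(1)$ on compact subsets of $\{t\le0\}$.

Take any sequence with $\ell\to\infty$, and pass to a limit of $(u,V)$. We have $X/\lambda^2\to0$ and $z\ge\e(1-u^2)-\varphi$. Together with \eqref{tilt}, this shows that the limit satisfies
\[
 \nabla_{x'}u=0,\qquad\partial_tu=V\partial_1u,\qquad\partial_1u\ge\e(1-u^2)\qquad\text{on }\{q>0\}.
\]
By \eqref{ancient}, $u=U(x_1+Vt)$ with $U'\ge0$ and $VU'=\cI U+f(U)$. The profile is not constant because $U'(0)\ge\e/7$. Its limits at $\pm\infty$ are zeros of $f$. Neither limit is $0$, because $U'\ge\e/6$ wherever $U$ is near $0$. So $U(\pm\infty)=\pm1$.

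For each $y\in\R$,
\[
 \int_\R U'\,\big(U(\cdot+y)+U(\cdot-y)-2U\big)=\int_\R\big(U\,U(\cdot+y)-U^2\big)'=0 .
\]
Hence $\int U'\cI U=0$, and $V\int(U')^2=\int_{-1}^1f=0$. Thus $V=0$, and the claim follows from Lemma \ref{l:Q}.

\smallskip
\emph{Step 2: $H(u)$ is nearly one-dimensional at time $-\tau_0$.} Fix a constant $r_0$ such that $\pm Q_{a_0}(x_1)\ge0.95$ for $\pm x_1\ge r_0-1$. Note that $0.95^2>\frac56$. Let $F:=H(u(-\tau_0,\cdot))$. For $|x_1|\le r_0$, let $\bar F(x_1)$ be the mean of $F(x_1,\cdot)$ over $\{|x'|<1\}$, with $\bar F=F$ if $d=1$. For $\pm x_1>r_0$, let $\bar F:=\pm H_*$. By Step 1, $F=\pm H_*$ on the unit balls around $\pm r_0\mathbf e_1$. Moreover, $\bar F$ is Lipschitz and $\|\bar F-H(Q_{a_0})\|_\infty=o(1)$. We claim that
\begin{equation}\label{hardy}
 \|F-\bar F\|\le Cr^{-\sigma}+C\int_{B_{2r}}(1+|y|)\,k\,q\sqrt z\,dy,
\end{equation}
where all functions are evaluated at time $-\tau_0$.

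If $\theta$ is a unit vector with $\theta_1\ge0$ and $\rho\ge1$, then \eqref{tilt} gives
\[
 0\le H_*-F(r_0\mathbf e_1+\rho\theta)\le C\int_1^\rho(q\sqrt z)(r_0\mathbf e_1+s\theta)\,ds .
\]
Multiply by $\rho^{-1-\sigma}$ and integrate over $\rho\in(1,r)$ and over $\theta$. The range $\rho>r$ contributes at most $Cr^{-\sigma}$ to the norm. This bounds the contribution of $\{x_1>r_0\}$ as in \eqref{hardy}, and $\{x_1<-r_0\}$ is treated in the same way.

For $|x_1|\le r_0$ and $d\ge2$, use Poincar\'e's inequality on $\{|x'|<1\}$ and integrate along rays in $x'$. This gives
\[
 \int_{|x'|<r}\frac{|F-\bar F|}{(1+|x'|)^{d+\sigma}}\,dx'\le C\int_{|x'|<r}\frac{|\nabla_{x'}F|}{(1+|x'|)^{d+\sigma-1}}\,dx' .
\]
Since $|\nabla_{x'}F|\le Cq\sqrt z$, we obtain \eqref{hardy}.

Next, test \eqref{area} with $(1+|y|)^2k$ times a cut-off function which equals $1$ on $B_{2r}$ and vanishes outside $B_{4r}\subset B_\ell$. This gives
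\[
 \int_{B_{2r}}(1+|y|)^2k\,q\le Cr^2Z(\tau_0)+Cr^{1-\sigma}\le Cr^{1-\sigma}.
\]
By the Cauchy--Schwarz inequality, the integral in \eqref{hardy} is at most $C(Z(\tau_0)r^{1-\sigma})^{1/2}\le Cr^{-\sigma}$. Hence $\|F-\bar F\|\le C\delta$.

\smallskip
\emph{Step 3: $u$ is nearly a travelling wave.} We have $(\partial_t-V\partial_1)H(u)=q\,(\partial_tu-V\partial_1u)$. By \eqref{tilt}, the norm of this function at time $-\tau$ is at most $C\lambda^{-1}\sqrt{Z(\tau)}+C\ell^{-\sigma}$. A translation by $O(\tau)$ changes the norm by at most a factor $C(1+\tau)^{d+\sigma}$. Integrating along characteristics and using \eqref{Z}, we find
\begin{equation}\label{transport}
 \big\|H(u(-\tau,\cdot))-\bar F(x_1-V(\tau-\tau_0))\big\|\le C\delta e^{1.1\tau}\qquad\text{for }1\le\tau\le S .
\end{equation}

Let $R_V$ be the kernel of $(2+V\partial_1-\cI)^{-1}$ on $\R$. It is given by $R_V(\xi)=\int_0^\infty e^{-2\tau}\bar p_\tau(\xi-V\tau)\,d\tau$, where $\bar p_\tau$ is the marginal of $p_\tau$. Hence $R_V>0$, $\int R_V=\frac12$, and $R_V\to R_0$ in $L^1$ as $V\to0$.

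We have $0\le f_0'+2\le\frac12$, $f_0(\pm1)=\mp H_*$ and $|\bar F|\le H_*$. So the map $U\mapsto R_V*(f_0(U)+2U+\bar F)$ preserves $\{|U|\le1\}$ and contracts both the $L^\infty$ distance and the $L^1$ distance. Its fixed point $U$ is Lipschitz and solves
\[
 VU'=\cI U+f_0(U)+\bar F .
\]
The layer $Q_{a_0}$ solves this equation with $H(Q_{a_0})+VQ_{a_0}'$ in place of $\bar F$. Therefore $U-Q_{a_0}\in L^1(\R)$ and $\|U-Q_{a_0}\|_\infty=o(1)$.

The difference $u(t,x)-U(x_1+V(t+\tau_0))$ solves a linear equation with potential at most $-\frac32$. Its source is the function estimated in \eqref{transport}. By Lemma \ref{l:lin} and \eqref{heat}, for $1\le\tau\le S$,
\begin{align}
 \big\|u(-\tau,\cdot)-U(x_1-V(\tau-\tau_0))\big\|
 &\le Ce^{-\frac32(S-\tau)}+C\delta\int_\tau^S(1+s-\tau)e^{-\frac32(s-\tau)}e^{1.1s}\,ds\notag\\
 &\le C\delta e^{1.1\tau}.\label{uU}
\end{align}
Here we used that $e^{-1.1S}\le\delta$.

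The function $\varrho:=\bar F-H(U)$ vanishes outside $[-r_0,r_0]$. Step 2 and \eqref{uU} at $\tau=\tau_0$ give $\|\varrho\|\le C\delta$. Thus
\begin{equation}\label{1d}
 VU'=\cI U+f(U)+\varrho,\qquad\|\varrho\|_{L^1(\R)}\le C\delta .
\end{equation}

\smallskip
\emph{Step 4: the wave is nearly the layer.} Choose $a=a_0+o(1)$ such that $W:=U-Q_a$ satisfies $\int_0^1W=0$. We claim that
\begin{equation}\label{W}
 \nu:=\|W\|_{L^1(\R)}+|V|\le C\delta .
\end{equation}
Let $b:=f'(Q_a)+2=3(1-Q_a^2)>0$. Then \eqref{1d} and the equation for $Q_a$ give
\[
 W=R_V*\big(bW-VQ_a'+\varrho+O(W^2)\big),\qquad Q_a'=R_0*(bQ_a').
\]

Suppose that $\nu/\delta\to\infty$ along a sequence with $\ell\to\infty$. Since $b$ vanishes at infinity, the operator $W\mapsto R_0*(bW)$ is compact on $L^1(\R)$. Since also $\|W\|_\infty=o(1)$, along a subsequence $a$ converges, $V/\nu\to V_\infty$, and $W/\nu\to W_\infty$ in $L^1$. The limits satisfy
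\[
 W_\infty=R_0*(bW_\infty-V_\infty Q_a'),\qquad\|W_\infty\|_{L^1}+|V_\infty|=1,\qquad\int_0^1W_\infty=0 .
\]
The kernel $R_0$ is even, so testing with $bQ_a'$ gives $V_\infty\int(Q_a')^2=0$. Hence $V_\infty=0$. The same test shows that equality holds in $|W_\infty|\le R_0*(b|W_\infty|)$. As $R_0>0$, the function $W_\infty$ has a strict sign almost everywhere. This contradicts $\int_0^1W_\infty=0$ and proves \eqref{W}.

The lemma follows from \eqref{uU} and \eqref{W} for $\tau\le S$. For $\tau\ge S$ it is trivial, because then $\delta e^{1.1\tau}\ge1$.
\end{proof}

\subsection{The effect of the corrector}\label{s:corr}

We now prove \eqref{goal} under the assumption \eqref{small}. Let
\[
 v:=u-Q_a,\qquad\hat v(t,\cdot):=k*|v(t-1,\cdot)|,\qquad\xi:=x_1+a,\qquad\beta:=\partial_1\chi(0).
\]
The function $v$ solves a linear equation with the smooth potential $1-u^2-uQ_a-Q_a^2$. By \eqref{smooth}, \eqref{heat}, \eqref{G} and Lemma \ref{l:rigid},
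\begin{equation}\label{vhat}
 |v|+|\nabla v|\le C\hat v,\qquad\hat v(P)+\cG[\hat v]\le C\delta .
\end{equation}

We first compute the commutator in $\cE$. Splitting the integral at $|y|=1$ gives
\[
 \int|v(t,x+y)-v(t,x)|K(y)\,dy\le C\hat v(t,x).
\]
Therefore \eqref{comm}, \eqref{crude} and $|V|\le C\delta$ imply
\[
 [\cI,\chi]\varphi=[\cI,\chi]Q_a'+O\big((\delta+\hat v)/\ell\big).
\]
Since $\int_{B_\rho}Q'(\xi+y_1)\,dy\le C\min\{\rho^d,\rho^{d-1}\}$, summation over dyadic shells yields
\[
 \int|y|\,Q'(\xi+y_1)K(y)\,dy\le C,\qquad
 \int\min\Big\{\frac{|y|^2}{\ell^2},\frac{|y|}\ell\Big\}Q'(\xi+y_1)K(y)\,dy\le C\ell^{-1-\sigma}.
\]
So in $[\cI,\chi]Q_a'$ we may replace $\chi(x+y)-\chi(x)$ by $\nabla\chi(x)\cdot y$, at the cost $O(\ell^{-1-\sigma})$. The terms which are linear in $y'$ vanish by symmetry. Moreover, $|\partial_1\chi(x)-\beta|\le C\ell^{-1}\min\{1,|x|/\ell\}$. With \eqref{far}, \eqref{scales} and \eqref{vhat} we arrive at
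\begin{equation}\label{E1}
 \cG\big[[\cI,\chi]\varphi\big]=\beta\,\cG\big[[\cI,\xi]Q_a'\big]+O(\delta/\ell).
\end{equation}

Next we compute the terms with $\gamma$. The function $\zeta:=\xi Q'(\xi)$ is bounded by Lemma \ref{l:Q}. On the core,
\[
 \big|Q^{-1}(u)\nabla u-\zeta\,\mathbf e_1\big|\le C(|v|+|\nabla v|).
\]
Indeed, if $|v|\le\frac1{20}$, this follows because $Q^{-1}$ is Lipschitz on $[-0.97,0.97]$. Otherwise it follows because both terms on the left are bounded. Hence $\gamma=\beta\zeta+O(\hat v/\ell)$ on the core.

Since $\cI Q_a'=-f'(Q_a)Q_a'$, we have $\cP\zeta=-[\cI,\xi]Q_a'+O(|v|)$. Applying \eqref{duh} to $\zeta$ and using \eqref{vhat}, we obtain
\begin{equation}\label{E2}
 \cG[q\gamma]-\gamma(P)=\beta\big(\cG[q\zeta]-\zeta(P)\big)+O(\delta/\ell)=\beta\,\cG\big[[\cI,\xi]Q_a'\big]+O(\delta/\ell).
\end{equation}

The leading terms of \eqref{E1} and \eqref{E2} cancel in $\cE$. Therefore
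\[
 |\cE|\le C\delta/\ell=C\big(\bar X\,\ell^{-1-\sigma}\big)^{1/2}\le\tfrac12X+C\ell^{-1-\sigma}.
\]
This is \eqref{goal}, and Proposition \ref{p:loc} is proved.

\subsection{Patching in time: proof of Proposition \ref{p:main}}\label{s:patch}

Let $\omega_\ell(x):=(1+|x/\ell|^2)^{-(d+1)/2}$. On the core define
\[
 \widehat M_\ell:=M_\ell-Q^{-1}(u)\,\nabla u\cdot\nabla\log\omega_\ell .
\]
For large $\ell$ we have $\e/7\le\widehat M_\ell\le C$, and $\log(\omega_\ell\widehat M_\ell)$ is a Lipschitz function of $\log\ell$, uniformly on the core. For $t\ge2$ set
\[
 \Lambda(t):=\int_1^{t-1}N(s)\,\frac{ds}s,\qquad m(t):=c_1t^{-A}e^{\kappa\Lambda(t)},\qquad
 \underline w(t,\cdot):=m(t)\,\omega_{\ell(t)}\,\widehat M_{\ell(t)}(t,\cdot).
\]
The constants $\kappa\in(0,1)$ and $A$ are chosen below. Note that $0\le\Lambda'(t)\le C\ell(t)^{-\sigma}$.

Fix a large constant $t_1$. By Lemma \ref{l:lin} and \eqref{heat}, $w(t,\cdot)\ge c\,e^{-2t}t^{-d/\sigma}k$ for $t\ge1$. Since $\omega_\ell$ decays faster than $k$, we can choose $c_1>0$, independently of $u$ and $w$, such that $w>\underline w$ on the core for $t\in[t_1/2,t_1]$. We claim that
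\begin{equation}\label{barrier}
 w>\underline w\quad\text{on the core for all }t\ge t_1 .
\end{equation}

Suppose that \eqref{barrier} fails. By the lower bound on $w$, the set on which it fails is compact on bounded time intervals. So there is a first time $t_0>t_1$ and a point $(t_0,x_0)\in\cC$ at which $w\le\underline w$. Translate this point to $P$ and take $\ell:=\ell(t_0)$, so that $\ell^{-1-\sigma}=1/t_0$. Fix $\eta\in C_c^\infty(B_2;[0,1])$ with $\eta=1$ on $B_1$, and put
\[
 \hat\omega(y):=\frac{\omega_\ell(x_0+y)}{\omega_\ell(x_0)},\qquad\chi(y):=\hat\omega(y)\,\eta(y/\ell).
\]
Then \eqref{chi} holds with a constant $C_0$ which depends only on $d$. On the core,
\begin{equation}\label{MPhi}
 \chi\widehat M_\ell=\Phi+O\big(\ell^{-1}\min\{1,|y|/\ell\}\big),\qquad\widehat M_\ell(P)=\Phi(P).
\end{equation}

At the times $t_0-\tau$ with $0<\tau\le S$ we have, on the core,
\[
 \frac{w}{m(t_0)\,\omega_\ell(x_0)}\ge\mu(\tau)\,\hat\omega\,\widehat M_\ell,\qquad
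 \log\mu(\tau):=(A-C_2)\frac\tau{t_0}-\kappa\int_0^\tau\Lambda'(t_0-s)\,ds .
\]
The constant $C_2$ accounts for replacing $\ell(t_0-\tau)$ by $\ell$. If $A\ge C_2$ and $t_1$ is large, then $\mu\ge\frac12$. Also $\mu\ge1+\log\mu$. By \eqref{duh}, $w(P)\ge\cG[qw]$. Hence
\[
 \Phi(P)\ge\cG[q\chi\widehat M_\ell]+\cG[q\chi\widehat M_\ell\log\mu]+c\,\cG[q(\hat\omega-\chi)] .
\]
For the first term we use \eqref{MPhi}, \eqref{far} and Proposition \ref{p:loc}. For the third term we use Lemma \ref{l:Gamma}. This gives
\begin{equation}\label{contact}
 \frac C{t_0}\ge c\int_0^{S-1}\Gamma(\tau)\int\frac{\hat\omega(y)\,q(u(-\tau-1,y))}{(\ell+|y|)^{d+\sigma}}\,dy\,d\tau+\cG[q\chi\widehat M_\ell\log\mu].
\end{equation}

If $|x_0+y|\le3\ell$, then $\hat\omega(y)\ge c(1+|x_0|/\ell)^{d+1}$, and thus $\hat\omega(y)(\ell+|y|)^{-d-\sigma}\ge c\,\ell^{-d-\sigma}$. So the first term on the right of \eqref{contact} is at least $c\,\Pi$, where
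\[
 \Pi:=\int_0^{S-1}\Gamma(\tau)\,\Lambda'(t_0-\tau)\,d\tau .
\]

We turn to the second term. Proposition \ref{p:loc} gives $\cG[q\chi\widehat M_\ell]\ge c$. The integrand of this expression with respect to $\tau$ is at most $C\Gamma(\tau)\le C$. Hence $\cG[\tau q\chi\widehat M_\ell]\ge c$. Moreover, by Fubini's theorem and Lemma \ref{l:Gamma},
\[
 \int_0^S\Gamma(\tau)\int_0^\tau\Lambda'(t_0-s)\,ds\,d\tau\le C\,\Pi+C\ell^{-3}.
\]
Therefore \eqref{contact} implies
\[
 \frac C{t_0}\ge(c-C\kappa)\,\Pi+\frac{c\,(A-C_2)}{t_0},
\]
where $c$ and $C$ do not depend on $\kappa$ or $A$. This is false if $\kappa$ is small and $A$ is large, which proves \eqref{barrier}.

Finally, for $t\ge t_1$, Lemma \ref{l:lin} and \eqref{barrier} give
\[
 w(t+1,0)\ge c\,\|w(t,\cdot)\|\ge c\,m(t)\,\frac{N(t)}t\ge c\,t^{-A}\,\frac d{dt}e^{\kappa\Lambda(t+1)} .
\]
Since $\Lambda(t_1+1)\le C$, Proposition \ref{p:main} follows by integration. \qed

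\subsection{Conclusion of the proof of Theorem \ref{t1}}

We first compare $\cA$ with $N$. Let $t\ge t_1$, $\ell=\ell(t)$ and $\chi=\eta(\cdot/\ell)$. By \eqref{comm}, $\cP(\chi\nabla u)=O(\ell^{-1})$. Applying \eqref{duh} at the base points $(t,x)$ with $x\in B_\ell$, we get
\[
 |\nabla u(t,x)|\le\frac C\ell+C\int_0^Se^{-\tau}\,p_\tau*\big(\chi\,q(u(t-\tau,\cdot))\big)(x)\,d\tau .
\]
Since $B_{2\ell}\subset B_{3\ell(t-\tau)}$ for $\tau\le S$, it follows that
\[
 \cA(t)\le C+CN(t)+C\int_0^Se^{-\tau}N(t-\tau)\,d\tau .
\]
Thus, for $T\ge2$,
\[
 \int_1^T\cA(t)\,\frac{dt}t\le C\log T+C\int_1^TN(t)\,\frac{dt}t .
\]

Let $u^h$ be the solution with initial datum $u_0+h\psi$. The derivative $\partial_hu^h$ solves the linearized equation with initial datum $\psi$. So Proposition \ref{p:main} applies to $w=\partial_hu^h/\|\psi\|$. We have
\[
 \int_J\partial_hu^h(t,0)\,dh\le2\qquad\text{and}\qquad|J|\le\frac2{\|\psi\|_\infty}\le\frac C{\|\psi\|}.
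\]
Integrating the estimate of Proposition \ref{p:main} over $J$ therefore gives \eqref{expmom}. Markov's inequality and the Borel--Cantelli lemma along $T=2^j$ then give \eqref{ae}, after enlarging $C$. \qed

\section{Proof of Theorem \ref{t2}}\label{s:random}

The mean $\langle\cdot\rangle$ is invariant under all translations of a $\Z^d$-stationary field. Hence $E'=-\langle(\partial_tu)^2\rangle$ and $E\le C$ for $t\ge1$. In particular, $L$ is nondecreasing.

The function $\Delta(y):=\langle(u(t,\cdot+y)-u(t,\cdot))^2\rangle$ satisfies $\Delta(y)\le2\Delta(\tilde y)+2\Delta(y-\tilde y)$. Averaging over $\tilde y\in B_{|y|}$ gives $\Delta(y)\le C|y|^\sigma E$. Thus
\begin{equation}\label{corr}
 \big\langle(u(t,\cdot+y)-u(t,\cdot))^2\big\rangle+\big\langle(1-u(t,\cdot)^2)^2\big\rangle\le C\Big(\frac{1+|y|}{L(t)}\Big)^\sigma .
\end{equation}

\subsection{The lower bound}

Let $\rho(t):=\langle|\nabla u|+q(u)\rangle$. Condition on $(Y_j)_{j\ne0}$ and apply \eqref{expmom} with $h=Y_0$ and $\psi=\mathbf 1_{[0,1)^d}$. By Assumption \ref{a} and Jensen's inequality, $\int_1^T\mathbb E\cA(t)\,dt/t\le C\log T$. For large $t$, stationarity gives $\mathbb E\cA(t)\ge c\,\ell(t)\rho(t)$.

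Let $\rho_j$ be the mean of $\rho$ over $[2^j,2^{j+1}]$, and let $\alpha_j:=\ell(2^j)\rho_j$. We have shown that
\begin{equation}\label{alpha}
 \sum_{j=0}^n\alpha_j\le C(n+1)\qquad\text{for all }n\ge0 .
\end{equation}

Since $\langle|u(\cdot+y)-u|\rangle\le\min\{2,|y|\rho\}$ and $\sigma<1$,
\[
 \int\big\langle|u(\cdot+y)-u|\big\rangle K(y)\,dy\le C\rho^\sigma .
\]
This bounds the first part of $E$ and also $\langle|\cI u|\rangle$. For the second part of $E$ we use
\[
 (1-u^2)^2\le C\big(q+f(u)^2\big)\le C\big(q+(\partial_tu)^2+|\cI u|\big).
\]
Hence $E\le C\rho^\sigma-CE'$. Averaging over $[2^j,2^{j+1}]$ gives $E(2^{j+1})\le C\rho_j^\sigma+C2^{-j}$, and thus
\[
 \frac{\ell(2^{j+1})}{L(2^{j+1})}\le C(\alpha_j+1).
\]
Both bounds in (i) now follow from \eqref{alpha} and the monotonicity of $L$.

\subsection{The upper bound}

Suppose that $L(t)\ge\ell(t)(\log t)^{3/\sigma}$ for all large $t$. We show that the solution then converges, which is incompatible with the symmetry of the data.

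Duhamel's formula for $\partial_tu$ and \eqref{G} give
\[
 \int_1^\infty\langle|\partial_tu|\rangle\,dt\le C+C\int_1^\infty\langle q\,|\partial_tu|\rangle\,dt .
\]
By the Cauchy--Schwarz inequality, the energy identity and $2^j=\ell(2^j)^{1+\sigma}$, we have for large $j$
\[
 \int_{2^j}^{2^{j+1}}\langle q\,|\partial_tu|\rangle\,dt\le C\big(2^j\rho_j\,E(2^j)\big)^{1/2}
 =C\,\alpha_j^{1/2}\Big(\frac{\ell(2^j)}{L(2^j)}\Big)^{\sigma/2}\le C(1+\alpha_j)\,j^{-3/2}.
\]
This is summable by \eqref{alpha}. Hence $u(t,\cdot)$ converges in the norm $\langle|\cdot|\rangle$ to a field $u_\infty$, which is a shift-covariant function of $(Y_j)$.

By \eqref{corr}, $u_\infty$ is almost surely constant in space and equal to $1$ or $-1$. By ergodicity its value is deterministic. On the other hand, $f$ is odd and the data are symmetric, so $\langle u(t,\cdot)\rangle=0$ for all $t$. This contradiction proves the first statement of (ii). Together with (i) it gives the value of the lower limit. \qed

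\begin{thebibliography}{99}

\bibitem{BG} R.~M. Blumenthal and R.~K. Getoor, Some theorems on stable processes, \emph{Trans. Amer. Math. Soc.} 95 (1960), 263--273.

\bibitem{BJ} K. Bogdan and T. Jakubowski, Estimates of heat kernel of fractional Laplacian perturbed by gradient operators, \emph{Comm. Math. Phys.} 271 (2007), 179--198.

\bibitem{Bray} A.~J. Bray, Domain-growth scaling in systems with long-range interactions, \emph{Phys. Rev. E} 47 (1993), 3191.

\bibitem{BR} A.~J. Bray and A.~D. Rutenberg, Growth laws for phase ordering, \emph{Phys. Rev. E} 49 (1994), R27.

\bibitem{CCS} X. Cabr\'e, E. Cinti and J. Serra, Stable solutions to the fractional Allen--Cahn equation in the nonlocal perimeter regime, arXiv:2111.06285.

\bibitem{CS} X. Cabr\'e and Y. Sire, Nonlinear equations for fractional Laplacians II: existence, uniqueness, and qualitative properties of solutions, \emph{Trans. Amer. Math. Soc.} 367 (2015), 911--941.

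\bibitem{CCMS} O. Chodosh, K. Choi, C. Mantoulidis and F. Schulze, Mean curvature flow with generic initial data, \emph{Invent. Math.} 237 (2024), 121--220.

\bibitem{CMJ} H. Christiansen, S. Majumder and W. Janke, Phase ordering kinetics of the long-range Ising model, \emph{Phys. Rev. E} 99 (2019), 011301.

\bibitem{CSV} E. Cinti, J. Serra and E. Valdinoci, Quantitative flatness results and $BV$-estimates for stable nonlocal minimal surfaces, \emph{J. Differential Geom.} 112 (2019), 447--504.

\bibitem{GM} M.~d.~M. Gonz\'alez and R. Monneau, Slow motion of particle systems as a limit of a reaction-diffusion equation with half-Laplacian in dimension one, \emph{Discrete Contin. Dyn. Syst.} 32 (2012), 1255--1286.

\bibitem{HLR} M. Hairer, K. L\^e and T. Rosati, The Allen--Cahn equation with generic initial datum, arXiv:2201.08426.

\bibitem{HP1} E. Hasani and S. Patrizi, The strongly nonlocal Allen--Cahn problem, preprint, 2025.

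\bibitem{HP2} E. Hasani and S. Patrizi, Interacting fronts in the strongly nonlocal Allen--Cahn equation, arXiv:2609.35666.

\bibitem{Hirsch} M.~W. Hirsch, Stability and convergence in strongly monotone dynamical systems, \emph{J. Reine Angew. Math.} 383 (1988), 1--53.

\bibitem{KO} R.~V. Kohn and F. Otto, Upper bounds on coarsening rates, \emph{Comm. Math. Phys.} 229 (2002), 375--395.

\bibitem{LC} B.~P. Lee and J.~L. Cardy, Phase ordering in one-dimensional systems with long-range interactions, \emph{Phys. Rev. E} 48 (1993), 2452.

\bibitem{vMP} P. van Meurs and S. Patrizi, Discrete dislocation dynamics with annihilation as the limit of the Peierls--Nabarro model in one dimension, arXiv:2209.06709.

\bibitem{PSV} G. Palatucci, O. Savin and E. Valdinoci, Local and global minimizers for a variational energy involving a fractional norm, \emph{Ann. Mat. Pura Appl.} 192 (2013), 673--718.

\bibitem{PV} S. Patrizi and E. Valdinoci, Relaxation times for atom dislocations in crystals, \emph{Calc. Var. Partial Differential Equations} 55 (2016), Art.~71.

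\end{thebibliography}
\end{document}
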